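# Infinite minimal surfaces in first-passage percolation in three and more dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the surface version of first-passage percolation, in which a hypersurface in $\mathbb R^d$ pays the integral of a bounded positive random weight. An infinite hypersurface that no compact modification can improve is a bigeodesic when $d=2$. On the lattice, it is the interface of a non-constant ground state of the disordered Ising ferromagnet.

We prove that such hypersurfaces exist almost surely in every dimension $d\ge3$, at any strength of disorder, in every rotation-invariant medium that is a finite-range function of independent noise. Their asymptotic normals form a dense set of positive Hausdorff dimension. For i.i.d. weights on $\mathbb Z^d$, we prove that they exist unless the normals of the Wulff shape are concentrated on a set of dimension less than two. The proof uses a variational formula for the flow constant to bound the roughness of minimal surfaces, and then a Kakeya-type estimate to show that these surfaces fill a positive fraction of space.

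## 1. Introduction

### 1.1 Overview

Kesten [13] proposed a version of first-passage percolation in which paths are replaced by hypersurfaces. We define it so that lattice and continuum media can be treated together.

Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d. with values in a Polish space, and let $V_z$ be the shifts. The weight is a measurable function $\tau(x,\omega)$ of $x\in\mathbb R^d$ and $\omega$ that is

1. lower semicontinuous in $x$, with $0<a\le\tau\le b<\infty$;
2. stationary: $\tau(x+z,\omega)=\tau(x,V_z\omega)$ for $z\in\mathbb Z^d$;
3. local: $\tau(x,\omega)$ depends only on the $\omega_z$ with $|z-x|\le R_0$.

For a set $A$ of locally finite perimeter, the weight of its boundary in a Borel set $U$ is
$$\mu_A(U):=\int_U\tau\,d|\nabla 1_A| .$$
We call $A$ *minimal* if $\mu_A(U)\le\mu_{A'}(U)$ whenever $U$ is bounded and open and $A\triangle A'\Subset U$. The empty set and $\mathbb R^d$ are minimal. The question is whether there are other minimal sets.

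There are two main examples.

- **Random Riemannian metrics.** Let $\tau(x)=F\big(\sum_{y}\chi(|x-y|)\big)$, where $y$ runs over a Poisson process, $\chi$ is continuous with compact support, and $F$ is continuous with values in $[a,b]$. The law of $\tau$ is rotation invariant. Minimal sets are bounded by complete area-minimizing hypersurfaces of the metric $\tau^{2/(d-1)}dx^2$.
- **The disordered ferromagnet.** Give the edges of $\mathbb Z^d$ i.i.d. couplings that are bounded away from $0$ and $\infty$. Minimal sets are then ground states of the Ising model with these couplings (Section 2.3).

In the plane, nontrivial minimal sets are bounded by bigeodesics, which are now known not to exist for continuous i.i.d. lattice weights [22]. We show that the opposite behavior begins in dimension three.

### 1.2 Minimal surfaces as a Kakeya problem

The usual way to look for a minimal set is to impose a flat boundary condition on a large ball and hope that the minimizing surface stays near the center. This should fail in $d=3$. A surface of size $L$ is predicted to wander by $L^\zeta$ with $\zeta>0$ [12, 19], so it should pass near the center with probability about $L^{-\zeta}$.

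However, the boundary condition may be chosen after looking at the medium. There are about $L^{(1-\zeta)(d-1)}$ distinguishable normal directions. The expected number of directions whose surface passes near the center is therefore $L^{d-1-d\zeta}$, which is large when
$$\zeta<\frac{d-1}{d}.\tag{1.1}$$
The planar exponent $\zeta=2/3$ violates (1.1). In three dimensions, (1.1) asks only for $\zeta<2/3$.

To turn this count into a proof, we must show that surfaces with different normals do not overlap too much. For flat surfaces this is classical. A planar set containing a line in every direction can have measure zero, but a subset of $\mathbb R^3$ containing a plane in every direction cannot [16]. We prove a version of this fact for Hölder surfaces, and we prove that random minimal surfaces have enough Hölder regularity to use it.

### 1.3 Main results

Throughout, $d\ge3$. Let $\beta_d\in(\frac12,1)$ be the solution of
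$$(2\beta-1)(2\beta+d-2)=\beta,\qquad\text{and let}\qquad s_d:=\frac{\beta_d}{1-\beta_d}.$$
Then $\beta_3=(1+\sqrt{17})/8\approx0.640$ and $s_3\approx1.781$. The numbers $s_d$ decrease to $1$, so $s_d<2\le d-1$.

For a unit vector $n$, let $H_n:=\{x:n\cdot x<0\}$. Let $\Theta(\omega)$ be the set of unit vectors $n$ for which some minimal set $A$ satisfies $\rho^{-1}A\to H_n$ in $L^1_{\rm loc}$ as $\rho\to\infty$. Dimension always means Hausdorff dimension.

**Theorem 1.1.** *Suppose that the law of $\tau$ is rotation invariant. Almost surely, $\Theta$ is dense in the sphere and $\dim\Theta\ge d-1-s_d>0$. In particular, there are uncountably many minimal sets.*

The general statement involves the limit shape. Define
$$\mathcal E_\Lambda(n):=\min\{\mu_A(\overline B_\Lambda):A=H_n\text{ outside }B_\Lambda\},\tag{1.2}$$
and let $\sigma_\Lambda$ be the area of a $(d-1)$-dimensional disc of radius $\Lambda$. The *flow constant* is $\varphi(n):=\lim_\Lambda\mathcal E_\Lambda(n)/\sigma_\Lambda$. It plays the role of the time-constant. Its one-homogeneous extension is convex (Theorem 3.1), so it is the support function of a convex body, the *Wulff shape*.

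We say that $n$ is *$\kappa$-curved* if the Wulff shape contains a ball of radius $\kappa$ that touches the supporting hyperplane with normal $n$. Equivalently, there is a vector $q$ such that
$$q\cdot n=\varphi(n),\qquad \varphi(p)\ge q\cdot p+\kappa(|p|-n\cdot p)\quad\text{for all }p\in\mathbb R^d.\tag{1.3}$$
We say that $n$ is *curved* if it is $\kappa$-curved for some $\kappa>0$. Almost every boundary point of a convex body lies in a ball contained in the body [18], so curved directions always exist.

**Theorem 1.2.** *Let $\kappa>0$, and let $\mathcal N$ be a compact set of $\kappa$-curved directions with $\dim\mathcal N>s_d$. Then $\Theta\cap\mathcal N\neq\varnothing$ almost surely.*

**Corollary 1.3.** *The disordered ferromagnet on $\mathbb Z^d$ almost surely has non-constant ground states if either of the following holds.*

1. *The surface area measure of the Wulff shape is not carried by a set of normals of dimension at most $s_d$.*
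2. *The flow constant is $C^{1,\alpha}$ away from the origin for some $\alpha>s_d/(d-1)$.*

Theorem 1.1 is unconditional. Corollary 1.3 is conditional: we have not verified its hypotheses for any lattice law. Its first condition holds as soon as the Wulff shape has one smooth, positively curved patch.

The roughness bound behind these results holds in every medium of Section 1.1, the lattice included.

**Theorem 1.4.** *Let $\beta\in(\beta_d,1)$ and $\kappa>0$. There is a constant $C$ such that for every $\kappa$-curved $n$ and every $L$, with probability tending to one as $\Lambda\to\infty$, every minimizer $A$ of (1.2) satisfies*
$$|A\triangle(A+v)|\le C|v|^\beta\Lambda^{d-1}\qquad\text{for all }v\perp n,\ |v|\le L.$$

### 1.4 Background on ground states

The existence of non-constant ground states of the disordered ferromagnet is an old problem; see Newman [20]. In the plane it is the bigeodesic problem, which was settled in the negative in [22].

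Bovier and Külske studied solid-on-solid approximations. They showed that weakly disordered interfaces are localized when $d\ge4$ [5], and ruled out translation-covariant interface states when $d=3$ [6]. Bassan, Gilboa and Peled [3] constructed non-constant ground states of the ferromagnet itself, for $d\ge4$ and sufficiently concentrated couplings. Theirs is the closest earlier result. It rests on localization of one interface, and it is not implied by ours. To our knowledge, existence was not known in $d=3$, or at arbitrary disorder in any dimension.

In periodic media, minimal sets exist in every direction [7]. Roughness bounds for a related model with harmonic elastic energy were proved by Dembin, Elboim, Hadas and Peled [11]. Rotation-invariant media are a standard way to remove the unknown limit shape from a problem in first-passage percolation; see [2, 4] for recent examples.

### 1.5 Background on the methods

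Our starting point is Krishnan's treatment of first-passage percolation as a homogenization problem [14]. There, the time-constant is characterized by a variational formula over stationary functions, and approximate minimizers come from a discounted cell-problem. We use a formula of the same kind for surfaces, with an $L^1$ penalty in place of the discount. Neither the existence of the flow constant [13, 23] nor its description by a cell-problem [8, 9] is new, but we include short proofs in the form that we need.

Weighing the entropy of a coarse description against concentration of measure is Alexander's method for paths [1]. Deducing wandering bounds from curvature is due to Newman and Piza [21]; the equation for $\beta_d$ returns their exponent $3/4$ when $d=2$. The second-moment argument for unions of thin sets is Córdoba's [10]. Unions of hyperplanes were studied by Marstrand [16] and, for fractal families, by Oberlin [25].

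## 2. Setup and notation

### 2.1 The penalized problems

Write $D:=d-1$ and $H:=H_n$. For $\lambda\in[0,1]$, let
$$\mathcal E_\Lambda(n,\lambda):=\min\{\mu_A(\overline B_\Lambda)+\lambda|A\triangle H|:A=H\text{ outside }B_\Lambda\}.\tag{2.1}$$
The minimum is attained because $\tau$ is lower semicontinuous. Comparison with $H$ shows that every minimizer satisfies
$$\operatorname{Per}(A;B_{3\Lambda})+\lambda|A\triangle H|\le C\Lambda^D.\tag{2.2}$$

Let $S$ be the set of uniformly bounded, $\mathbb Z^d$-stationary random functions in $BV_{\rm loc}(\mathbb R^d)$. The penalized cell-problem is
$$\Phi_\lambda(p):=\inf_{f\in S}E\Big[\int_{[0,1)^d}\tau\,d|\nabla(p\cdot x+f)|+\lambda\int_{[0,1)^d}|f|\,dx\Big].$$
The function $\Phi_\lambda$ is a seminorm with $\Phi_\lambda(p)\le b|p|$. In particular, it is $b$-Lipschitz.

### 2.2 Almost minimal sets

A set $A$ is *$\lambda$-minimal* in an open set $O$ if
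$$\mu_A(U)\le\mu_{A'}(U)+\lambda|A\triangle A'|$$
whenever $U$ is open and $A\triangle A'\Subset U\Subset O$. Minimizers of (2.1) are $\lambda$-minimal in $B_\Lambda$. We use a representative of $A$ whose topological boundary $\partial A$ is the support of $\nabla1_A$.

The following facts are routine, and are proved in the Appendix.

**Lemma 2.1.**

1. *Let $A$ be $\lambda$-minimal in $B_\rho(x)$, with $x\in\partial A$ and $\lambda\rho\le c$. Then $A$ and its complement each have volume at least $c\rho^d$ in $B_\rho(x)$, and $c\rho^D\le\operatorname{Per}(A;B_\rho(x))\le C\rho^D$.*
2. *If $A$ minimizes (2.1), $x\in\partial A$ and $|n\cdot x|\ge\rho$, then $|(A\triangle H)\cap B_\rho(x)|\ge c\rho^d$.*
3. *If $A$ minimizes (2.1) and $\rho\le\Lambda$, then $\partial A\cap B_{2\Lambda}$ meets at most $C(\Lambda/\rho)^D$ cubes of any grid of side $\rho$.*
4. *If $A_k$ is $\lambda_k$-minimal in $B_{L_k}$, with $\lambda_k\to0$ and $L_k\to\infty$, then a subsequence converges in $L^1_{\rm loc}$ to a minimal set.*

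A *cell* is a cube $y+(0,1)^d$ with $y\in\mathbb Z^d$. Let $\alpha(y)\in\{0,1\}$ be the majority value of $1_A$ on the cell $Z$ at $y$. The relative isoperimetric and trace inequalities give
$$\int_Z|1_A-\alpha(y)|+\int_{\partial Z}|1_A-\alpha(y)|\le C_d\operatorname{Per}(A;Z).\tag{2.3}$$
Here and below, boundary integrals involve inner traces. Similarly, if $\alpha$ differs on two adjacent cells, then $A$ has perimeter at least $c$ in the union of their closures.

### 2.3 The lattice as a special case

Identify the sites of $\mathbb Z^d$ with cells, and suppose that the couplings lie in $[a,b_0]$. On the face between two cells, let $\tau$ equal their coupling, taking the minimum where faces meet. Inside cells, let $\tau=b$, where $b>\max(C_d,1)b_0$.

By (2.3), rounding $A$ to its majority value on a cell strictly lowers its weight, unless $A$ has no perimeter in that cell. Hence minimal sets are unions of cells, and they are ground states of the ferromagnet. The same rounding shows that $\varphi$ is the lattice flow constant.

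### 2.4 Notation

Constants $c,C$, and those implicit in $\lesssim$, may depend on $d,a,b,R_0$, on $\kappa$ and $\mathcal N$, and on fixed exponents. They never depend on $n$, $\lambda$ or a length scale. The radius $\Lambda$ is always sent to infinity first, and *with high probability* refers to this limit.

Minimizers are selected measurably. We complete the probability space, so that events defined by the existence of a set of finite perimeter, which are analytic, are measurable.

For a probability measure $\eta$, write $f*\eta(x):=\int f(x+y)\,\eta(dy)$. Let $\eta_r$ be the uniform measure on $(0,r)^d$. For a set $A$ that agrees with $H$ outside $B_\Lambda$, we use the following quantities.

| Description | Definition |
|---|---|
| Smoothed indicator | $u_r:=1_A*\eta_r$ |
| Tilt at scale $r$ | $\mathcal T(r):=\Lambda^{-D}\int(\lvert\nabla u_r\rvert+n\cdot\nabla u_r)\,dx$ |
| Inversions, for $n\cdot v\ge0$ | $\mathcal D(v):=\Lambda^{-D}\int(1_A(x+v)-1_A(x))_+\,dx$ |
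| Roughness at scale $t$ | $W(t):=\sup\{\mathcal D(v):v\perp n,\ \lvert v\rvert\le t\}$ |

The last three vanish when $A=H$. The function $\mathcal D$ is subadditive, so $W(Ct)\lesssim W(t)$. If (2.2) holds, then $\mathcal T(r)\lesssim1$ for $dr\le\Lambda$, and $\mathcal D(v)\lesssim|v|$ for $|v|\le\Lambda$.

Finally, $u_r-1_H*\eta_r$ is compactly supported in $B_{\Lambda+dr}$. Therefore
$$\int_{B_{\Lambda+dr}}\nabla u_r=-\sigma_\Lambda n+O(r\Lambda^{D-1}).\tag{2.4}$$

## 3. Outline of proof

### 3.1 The variational formula and coarse-graining

**Theorem 3.1.** *As $\Lambda\to\infty$, $\mathcal E_\Lambda(n)/\sigma_\Lambda\to\Phi_0(n)$ in $L^1$. Thus $\varphi=\Phi_0$. Moreover,*
$$\limsup_{\Lambda\to\infty}\frac{E\,\mathcal E_\Lambda(n,\lambda)}{\sigma_\Lambda}\le\Phi_\lambda(n)+C\lambda.\tag{3.1}$$

Pieces of paths can be joined end to end, but pieces of surfaces generally cannot, because their boundaries do not match. The cell-problem gets around this difficulty: when all lattice translates of one piece are added up, their boundaries cancel. This leads to the main estimate.

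**Proposition 3.2.** *Fix $n$, $\lambda\in[0,1]$, integers $1\le t\le r$ with $r\ge2$, and $\lambda'\in[0,1/r]$. With high probability, every minimizer $A$ of $\mathcal E_\Lambda(n,\lambda)$ satisfies*
$$\frac1{\Lambda^{D}}\Big[\int_{B_{\Lambda+dr}}\Phi_{\lambda'}(\nabla u_r)-\mu_A(\overline B_\Lambda)\Big]\lesssim\frac{1+W(t)}r+\sqrt{\frac{\log r}{r\,t^{d-2}}}+\lambda'\big(1+W(r)\big).$$

These two results are proved in Section 4.

### 3.2 Flatness

In a curved direction, Proposition 3.2 bounds the tilt in terms of the roughness at a smaller scale. The next lemma is deterministic, and bounds the roughness in terms of the tilt.

**Lemma 3.3.** *Let $\gamma\in(0,\frac12]$, let $L$ be a power of two, and let $\Lambda\ge10dL$. Suppose that $A=H$ outside $B_\Lambda$, that (2.2) holds, and that $\mathcal T(r)\lesssim r^{-2\gamma}$ for $r=1,2,4,\dots,L$. Then $\mathcal D(v)\lesssim|v|^{1-\gamma}$ whenever $n\cdot v\ge0$ and $|v|\le L$.*

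Alternating between the two estimates proves Theorem 1.4. It also shows that a very small penalty holds the surface near a prescribed plane.

**Proposition 3.4.** *Let $\beta\in(\beta_d,1)$, let $n$ be $\kappa$-curved, and let $L\ge2$ be a power of two. Set $\lambda_L:=L^{\beta-2}$. For all large $\Lambda$, with probability at least $1/2$, the minimizer of $\mathcal E_\Lambda(n,\lambda_L)$ satisfies*
$$|A\triangle H|\lesssim L^\beta\Lambda^D,\qquad \mathcal D(v)\lesssim|v|^\beta\quad\text{whenever }n\cdot v\ge0.\tag{3.2}$$

These results are proved in Section 5.

### 3.3 Hölder pieces and their union

Fix $\zeta\in(\beta,1)$. For a set $A$, a direction $n$ and a ball $B$, define
$$I(A,n,B):=\big|\{(x,x')\in B\times B:\ x\notin A,\ x'\in A,\ n\cdot x\le n\cdot x'\}\big| .$$

**Lemma 3.5.** *There is a constant $K$ such that the following holds for large $L$ and $\Lambda\ge100dL$. If a minimizer $A$ of $\mathcal E_\Lambda(n,\lambda_L)$ satisfies (3.2), then there is a set $\Sigma\subset B_{3\Lambda/4}$ with these properties.*

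1. *$c\Lambda^D\le|\Sigma|\le C\Lambda^D$, and each line parallel to $n$ meets $\Sigma$ in length at most $2$.*
2. *For $x,x'\in\Sigma$, we have $|n\cdot x|\le KL^\zeta$ and $|n\cdot(x-x')|\le K(1+|x-x'|^\zeta)$.*
3. *If $\operatorname{dist}(x,\Sigma)\le\sqrt d$, then $\partial A$ meets $B_K(x)$, and $I(A,n,B_\rho(x))\le K\rho^{2d-1+\zeta}$ for all $\rho\ge1$.*

We take one piece $\Sigma$ for each of many directions and heights. Their union fills a fraction of space that does not depend on $L$. Since $\lambda_L\to0$, a limit of the corresponding sets is minimal. This is carried out in Section 6.

## 4. Proofs related to the variational formula

### 4.1 Proof of Theorem 3.1

We first prove the theorem assuming Proposition 3.2, whose proof does not use it.

Let $f\in S$, and suppose that the expectation $e_f$ in the definition of $\Phi_\lambda(n)$ is finite. Put $A_s:=\{n\cdot x+f<s\}$, and let $z_s$ be a lattice point nearest to $sn$. Problem (2.1) translated by $z_s$ has the same law as the original problem.

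As a competitor in the translated problem, use $A_s$ inside $B_\Lambda(z_s)$ and $H+z_s$ outside. Joining these sets along the sphere costs $O(\Lambda^{D-1})$, because $f$ is bounded. Replacing $H+sn$ by $H+z_s$ in the penalty costs at most $C\lambda\sigma_\Lambda$.

Now average over $s\in[0,T]$. The sets $\partial A_s$ and $A_s\triangle(H+sn)$ all lie in one slab of width $T+2\|f\|_\infty$. The coarea formula, the layer-cake formula and stationarity give
$$E\,\mathcal E_\Lambda(n,\lambda)\le\Big(\frac{T+2\|f\|_\infty+C}{T}\,e_f+C\lambda+o(1)\Big)\sigma_\Lambda .$$
Let $\Lambda\to\infty$, then let $T\to\infty$, and optimize over $f$. This proves (3.1).

For the lower bound, apply Proposition 3.2 with $t=1$ and $\lambda=\lambda'=0$. By (2.4) and the subadditivity of $\Phi_0$, with high probability
$$\mathcal E_\Lambda(n)/\sigma_\Lambda\ge\Phi_0(n)-C\sqrt{(\log r)/r}.$$
The left side is bounded and $r$ is arbitrary. Together with (3.1) for $\lambda=0$, this gives convergence in $L^1$. ∎

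### 4.2 Proof of Proposition 3.2

Let $Q:=(0,r)^d$, and write $\nu_A(U):=\nabla1_A(U)\in\mathbb R^d$. For a union of cells $B\subset Q$, define
$$m(B):=\min_{F\subset Q}\Big\{\mu_F(Q)+\int_{\partial Q}\tau\,|1_F-1_B|+\lambda'|F\triangle B|\Big\}.$$
The first two terms are the weight in $\overline Q$ of the set $F$, extended outside $Q$ by the reflections of $B$ in the faces. So the minimum is attained.

We use two claims, which are proved after the proposition.

**Claim 4.1.** $\Phi_{\lambda'}(\nu_B(Q))\le E\,m(B)+C\lambda'r^D$.

**Claim 4.2.** $P\big(m(B)\le E\,m(B)-xr^{D/2}\big)\le Ce^{-cx^2}$ *for $x\ge0$.*

The proof takes four steps.

**1. Describing a set by a short word.** We construct a map $\pi:\{0,\dots,r-1\}^d\to\mathbb Z^d$ with the following properties:

- $|n\cdot(\pi(y)-y)|\le1$ and $|\pi(y)-y|\lesssim r$ for every $y$;
- $|\pi(y)-y|\lesssim t$ if the cell at $y$ touches $\partial Q$;
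- the image of $\pi$ lies in a union $\mathcal S$ of $k\lesssim(r/t)^{d-2}$ axis-parallel lattice segments, each of length $\lesssim r$.

Suppose that the cell at $y$ touches a face with normal $e_i$, and fix one such face. Choose $j\ne i$ maximizing $|n_j|$. Round the other $d-2$ coordinates of $y$ down to multiples of $t$. This changes $n\cdot y$ by at most $dt|n_j|$. So we can restore $n\cdot y$, up to an error of $1$, by changing $y_j$ by an integer of size $\lesssim t$.

For the remaining cells, choose $j$ maximizing $|n_j|$ over all coordinates. Set the other coordinates to zero, and adjust $y_j$ in the same way. This uses one more segment.

For a word $w\in\{0,1\}^{\mathcal S}$, let $B(w)$ be the union of the cells with $w(\pi(y))=1$. Let $J(w)$ be $k$ plus the number of times that $w$ changes value along the segments. A word is determined by its first value on each segment and the positions of its changes. So at most $r^{Cj}$ words have $J(w)=j$.

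For a large constant $C_1$, Claim 4.2 and a union bound show that
$$Y:=\max_w\Big[r^{-D}\big(E\,m(B(w))-m(B(w))\big)_+^2-C_1J(w)\log r\Big]_+$$
satisfies $Ee^{cY}\le C$. Let $Y_z$ be the corresponding variable for the cube $Q+z$.

**2. The estimate in one cube.** Let $w_z:=\alpha(z+\cdot)|_{\mathcal S}$ be the word read from $A$. Put $B_z:=B(w_z)+z$ and $J_z:=J(w_z)$. By the divergence theorem,
$$|\nu_A(Q+z)-\nu_{B_z}(Q+z)|\le\int_{\partial Q+z}|1_A-1_{B_z}|.$$
Use $A\cap(Q+z)$ as a competitor in the translated problem $m$. Claim 4.1 and the definition of $Y_z$ give
$$\begin{aligned}\Phi_{\lambda'}(\nu_A(Q+z))\le{}&\mu_A(Q+z)+C\int_{\partial Q+z}|1_A-1_{B_z}|+\lambda'\int_{Q+z}|1_A-1_{B_z}|\\&+C\lambda'r^D+r^{D/2}\sqrt{Y_z+C_1J_z\log r}.\end{aligned}\tag{4.1}$$

Let $\mathcal Z$ be the set of $z\in\mathbb Z^d\cap B_{\Lambda+2dr}$ for which $Q+z$ meets $\partial A$. For the other $z$ in this ball, the left side of (4.1) is zero. The translates of $Q$ form $r^d$ grids, so Lemma 2.1(3) gives $|\mathcal Z|\lesssim r\Lambda^D$.

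**3. The sum of the $Y_z$.** Fix one of these grids, and group it into nested grids of sides $2r,4r,\dots$, up to side about $\Lambda$. Call a collection of its cubes in $B_{2\Lambda}$ *admissible* if, for each $j$, it is covered by $C(\Lambda/2^jr)^D$ cubes of the grid of side $2^jr$. By Lemma 2.1(3), the cubes indexed by $\mathcal Z$ form an admissible collection.

An admissible collection can be described from the top scale down, by listing the occupied children of each occupied cube. Hence there are at most $\exp(C(\Lambda/r)^D)$ of them.

The cubes of the grid split into a bounded number of classes, within each of which the $Y_z$ are independent. So for a fixed admissible collection, Hölder's inequality gives $E\exp(c\sum Y_z)\le\exp(C(\Lambda/r)^D)$. Take a union bound over the collections and the $r^d$ grids. Outside an event of probability at most $r^d\exp(-(\Lambda/r)^D)$, every minimizer satisfies
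$$\sum_{z\in\mathcal Z}Y_z\lesssim r\Lambda^D.$$

**4. Summing over translates.** By (2.2) and (2.3), a lattice vector $v$ with $|n\cdot v|\le1$ and $|v|\lesssim r$ satisfies
$$\sum_{|y|\le3\Lambda/2}|\alpha(y+v)-\alpha(y)|\lesssim(1+W(|v|))\Lambda^D.$$
Apply this with $v=\pi(y_0)-y_0$ for each cell $y_0$ of $Q$, and use (2.3) once more. We obtain
$$\sum_{z\in\mathcal Z}\int_{\partial Q+z}|1_A-1_{B_z}|\lesssim r^D(1+W(t))\Lambda^D,\qquad\sum_{z\in\mathcal Z}\int_{Q+z}|1_A-1_{B_z}|\lesssim r^d(1+W(r))\Lambda^D.$$

The function $\alpha$ changes value across $\lesssim\Lambda^D$ edges in $B_{2\Lambda}$, and the segments contain $\lesssim kr$ edges. Therefore $\sum_{\mathcal Z}J_z\lesssim kr\Lambda^D$. By the Cauchy–Schwarz inequality,
$$r^{-d}\sum_{z\in\mathcal Z}r^{D/2}\sqrt{Y_z+C_1J_z\log r}\lesssim r^{-D/2}\sqrt{k\log r}\;\Lambda^D\lesssim\sqrt{\frac{\log r}{r\,t^{d-2}}}\;\Lambda^D.$$
Each point lies in at most $r^d$ translates of $Q$, so
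$$r^{-d}\sum_{z\in\mathcal Z}\mu_A(Q+z)\le\mu_A(\overline B_\Lambda)+Cr\Lambda^{D-1}.$$

Finally, $\nabla u_r(x)=r^{-d}\nu_A(Q+x)$ for almost every $x$. If $x$ lies in the cell at $z$, then $|\nu_A(Q+x)-\nu_A(Q+z)|$ is at most the perimeter of $A$ within distance $\sqrt d$ of $\partial Q+z$. Hence
$$\int_{B_{\Lambda+dr}}\Phi_{\lambda'}(\nabla u_r)\le r^{-d}\sum_{z\in\mathcal Z}\Phi_{\lambda'}(\nu_A(Q+z))+C\Lambda^D/r.$$
Inserting (4.1) and the preceding bounds completes the proof. ∎

*Proof of Claim 4.1.* Let $p:=\nu_B(Q)$, so that $|p|\lesssim r^D$. Choose minimizers $F_z\subset Q+z$ of the translated problems in a stationary way. Let $g_z:=1_{F_z}-1_{B+z}$, extended by zero outside $Q+z$.

Consider the measure $\sum_z(\nabla1_{B+z})|_{Q+z}$. It is carried by the faces of the cells. Each face normal to $e_i$ receives exactly one translate of every interior face of $Q$ normal to $e_i$. So its density on that face is $p_ie_i$. That is, this measure equals $\nabla(p\cdot\lfloor x\rfloor)$.

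It follows that $u:=p\cdot\lfloor x\rfloor+\sum_zg_z$ satisfies
$$\nabla u=\sum_z\big[(\nabla1_{F_z})|_{Q+z}+(\nabla g_z)|_{\partial Q+z}\big].$$
The function $f:=u-p\cdot x$ belongs to $S$, and $|f|\le\sqrt d\,|p|+\sum_z|g_z|$. By the triangle inequality and stationarity, its cost in the definition of $\Phi_{\lambda'}(p)$ is at most $E\,m(B)+\lambda'\sqrt d\,|p|$. ∎

*Proof of Claim 4.2.* We use the following consequence of Talagrand's convex distance inequality [24, Theorem 4.1.1]. Suppose that a function $m$ of independent variables satisfies
$$m(\omega')\le m(\omega)+\sum_zc_z(\omega)1_{\{\omega_z\ne\omega'_z\}},\qquad\sum_zc_z(\omega)^2\le v^2,$$
for all $\omega,\omega'$. Then $m$ differs from its median by more than $xv$ with probability at most $4e^{-x^2/4}$.

Let $F$ be the minimizer for $\omega$, and use it as a competitor for $\omega'$. We may take
$$c_z=b\operatorname{Per}(F;Q\cap\overline B_{R_0}(z))+b\,\mathcal H^{D}(\partial Q\cap\overline B_{R_0}(z)).$$
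Comparing $F$ with $F\setminus B_{R_0+1}(z)$ gives $c_z\le C$. Comparing $F$ with the empty set, and using $\lambda'\le1/r$, gives $\sum_zc_z\lesssim r^D$. So $v^2\lesssim r^D$. The mean differs from the median by $O(v)$, and the claim follows. ∎

## 5. Proofs related to flatness

### 5.1 Proof of Theorem 1.4 and Proposition 3.4

We assume Lemma 3.3 for now. We may take $L$ to be a power of two. Define
$$\Psi(\theta):=\frac12+\frac{\theta}{2(2\theta+d-2)}.$$
This function is increasing, fixes $\beta_d$, and satisfies $\Psi(\theta)<\theta$ for $\theta>\beta_d$. So there is a finite sequence $1=\theta_0>\theta_1>\dots>\theta_\ell=\beta$ with $\theta_{j+1}>\Psi(\theta_j)$.

Suppose that $W(t)\lesssim t^\theta$ for $t\le L$, where $\theta\in[\beta,1]$. For $2\le r\le L$, the choice $t=\lceil r^{1/(2\theta+d-2)}\rceil$ gives
$$\frac{1+W(t)}r+\sqrt{\frac{\log r}{r\,t^{d-2}}}\lesssim r^{2\Psi(\theta)-2}\sqrt{\log r}.\tag{5.1}$$
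For each $L$ we use Proposition 3.2 only finitely many times. We work on the event that all these applications are valid.

**1. The iteration.** Let $A$ minimize (2.1) for some fixed $\lambda$, and suppose that
$$\mu_A(\overline B_\Lambda)\le\varphi(n)\sigma_\Lambda+CL^{2\beta-2}\Lambda^D.\tag{5.2}$$
Apply (1.3) with $p=-\nabla u_r$, and integrate using (2.4). This gives
$$\int_{B_{\Lambda+dr}}\varphi(\nabla u_r)\ge\varphi(n)\sigma_\Lambda+\kappa\mathcal T(r)\Lambda^D-Cr\Lambda^{D-1}.$$

Assume that $W(t)\lesssim t^{\theta_j}$ for $t\le L$, as is the case for $j=0$. Proposition 3.2 with $\lambda'=0$, together with (5.1) and (5.2), yields
$$\mathcal T(r)\lesssim L^{2\beta-2}+r^{2\theta_{j+1}-2}\lesssim r^{2\theta_{j+1}-2},\qquad r=2,4,\dots,L.$$
The same bound is trivial for $r=1$. Lemma 3.3 with $\gamma=1-\theta_{j+1}$ now gives $\mathcal D(v)\lesssim|v|^{\theta_{j+1}}$ for $|v|\le L$. After $\ell$ steps, we have
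$$\mathcal D(v)\lesssim|v|^\beta\qquad\text{for }n\cdot v\ge0,\ |v|\le L.\tag{5.3}$$

When $\lambda=0$, (5.2) holds with high probability by Theorem 3.1. This proves Theorem 1.4.

**2. The cost of the penalty.** Keep $\lambda=0$, and apply Proposition 3.2 with $r=L$ and $\lambda'=\lambda_L\le1/L$. By (5.1) and (5.3), its right side is
$$\lesssim L^{2\beta-2}+\lambda_LL^\beta=2L^{2\beta-2}.$$
Now use (5.2), (2.4) and the subadditivity of $\Phi_{\lambda_L}$, and let $\Lambda\to\infty$. We get the deterministic inequality
$$\Phi_{\lambda_L}(n)\le\varphi(n)+CL^{2\beta-2}.\tag{5.4}$$

**3. The penalized minimizer.** Let $X:=\mathcal E_\Lambda(n,\lambda_L)-\mathcal E_\Lambda(n)\ge0$. By Theorem 3.1 and (5.4), $EX\lesssim L^{2\beta-2}\Lambda^D$ for large $\Lambda$. So $X\lesssim L^{2\beta-2}\Lambda^D$ with probability at least $3/4$.

The minimizer $A$ of $\mathcal E_\Lambda(n,\lambda_L)$ is a competitor in (1.2). Hence
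$$\lambda_L|A\triangle H|\le X,\qquad\mu_A(\overline B_\Lambda)\le\mathcal E_\Lambda(n)+X.$$
The first inequality gives $|A\triangle H|\lesssim L^\beta\Lambda^D$. Outside an event of vanishing probability, the second gives (5.2), and therefore (5.3). For $|v|>L$, we use $\mathcal D(v)\le2\Lambda^{-D}|A\triangle H|$. This proves Proposition 3.4. ∎

### 5.2 Proof of Lemma 3.3

Since $\mathcal D$ is subadditive, we may treat translations parallel and perpendicular to $n$ separately. The case $|v|\le1$ follows from $\mathcal D(v)\lesssim|v|$.

**1. Translations along $n$.** We have $\|1_A-u_s\|_{L^1(B_{2\Lambda})}\lesssim s\Lambda^D$ and $(n\cdot\nabla u_s)_+\le|\nabla u_s|+n\cdot\nabla u_s$. Therefore, for $1\le\xi\le L$ and dyadic $s\le L$,
$$\mathcal D(\xi n)\lesssim s+\xi\,\mathcal T(s)\lesssim s+\xi s^{-2\gamma}.$$
Take $s$ comparable to $\xi^{1/(1+2\gamma)}$. Since $\gamma\le\frac12$, we have $1/(1+2\gamma)\le1-\gamma$. Using subadditivity to extend the range, we obtain
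$$\mathcal D(\xi n)\lesssim\xi^{1-\gamma},\qquad0<\xi\le2dL.\tag{5.5}$$

**2. Perpendicular translations, after averaging along $n$.** Let $v\perp n$, and let $r\le L$ be a power of two comparable to $|v|$. Write $\nabla_\perp$ for the component of the gradient perpendicular to $n$. Since $|\nabla_\perp u|^2\le2|\nabla u|(|\nabla u|+n\cdot\nabla u)$, the Cauchy–Schwarz inequality gives
$$\|\nabla_\perp u_s\|_1\lesssim s^{-\gamma}\Lambda^D\qquad\text{for dyadic }s\le L.\tag{5.6}$$

For a measure $\eta$, let $\eta^n$ be its image under $x\mapsto(n\cdot x)n$. Let $\rho_{s,r}$ be the uniform measure on $s\mathbb Z^d\cap[0,r)^d$. Define $U_s:=u_s*\rho_{s,r}^n$, so that $U_r=u_r$. Then
$$U_{2s}-U_s=(u_s*\rho_{s,2s}-u_s*\rho_{s,2s}^n)*\rho_{2s,r}^n .$$
The two terms in parentheses differ only by translations perpendicular to $n$, of length $\lesssim s$. So (5.6) gives $\|U_{2s}-U_s\|_1\lesssim s^{1-\gamma}\Lambda^D$. In the same way, (2.2) gives $\|U_1-1_A*\eta_r^n\|_1\lesssim\Lambda^D$. Summing over dyadic $s<r$,
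$$\|u_r-1_A*\eta_r^n\|_1\lesssim r^{1-\gamma}\Lambda^D.$$
Let $g:=1_A(\cdot+v)-1_A$. Using (5.6) once more with $s=r$, we conclude that
$$\|g*\eta_r^n\|_1\lesssim r^{1-\gamma}\Lambda^D.\tag{5.7}$$

**3. Removing the average.** Averaging loses mass only through cancellation:
$$\|g\|_1=\|g*\eta_r^n\|_1+2\int\min(g_+*\eta_r^n,\ g_-*\eta_r^n).\tag{5.8}$$
We show that cancellation requires overhangs, which (5.5) controls.

Let $T:=[-dr,dr]$. For $P\subset T$, let $\delta(P)$ be the least measure of the symmetric difference between $P$ and an initial segment of $T$. Initial segments are nested, so
$$\min(|P\setminus P'|,|P'\setminus P|)\le\delta(P)+\delta(P').$$
We also have
$$\delta(P)\le2\iint_{T\times T}\frac{1\{\xi<\xi',\ \xi\notin P,\ \xi'\in P\}}{\xi'-\xi}\,d\xi\,d\xi'.\tag{5.9}$$
To see this, let $\xi_0$ be the endpoint of an optimal segment. For each $\xi'>\xi_0$, optimality says that at least half of $[\xi_0,\xi']$ lies outside $P$. So each point of $P$ above $\xi_0$ contributes at least $1/2$ to the integral over pairs above $\xi_0$. The points of $T\setminus P$ below $\xi_0$ are handled symmetrically.

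Let $P_x:=\{\xi\in T:x+\xi n\in A\}$. As a measure on the line $\mathbb Rn$, $\eta_r^n$ is supported in $Tn$ and has density at most $C/r$. So the minimum in (5.8) at the point $x$ is at most $Cr^{-1}(\delta(P_x)+\delta(P_{x+v}))$. By (5.9) and (5.5),
$$\frac1r\int\delta(P_x)\,dx\lesssim\Lambda^D\int_0^{2dr}\mathcal D(\xi n)\frac{d\xi}\xi\lesssim r^{1-\gamma}\Lambda^D.$$
Together with (5.7) and (5.8), this gives $\|g\|_1\lesssim r^{1-\gamma}\Lambda^D$. ∎

## 6. Proofs related to the existence of minimal sets

### 6.1 Proof of Theorem 1.2

We complete the proofs of the main results before proving Lemma 3.5.

By passing to a compact subset, we may assume that $\mathcal N$ has diameter at most $1$. Choose $\beta_d<\beta<\zeta<1$ such that $s:=\zeta/(1-\zeta)<\dim\mathcal N$.

For $x\in\mathbb Z^d$ and dyadic $L$, let $\mathcal A_L(x)$ be the event that there are $n\in\mathcal N$ and a set $A$ such that

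- $A$ is $\lambda_L$-minimal in $B_L(x)$,
- $\partial A$ meets $B_K(x)$, and
- $I(A,n,B_\rho(x))\le K\rho^{2d-1+\zeta}$ for $1\le\rho\le L$.

These events decrease in $L$, and their probability does not depend on $x$. We show that this probability is bounded below uniformly in $L$.

**1. A family of surfaces.** By Frostman's lemma [17, Chapter 8], $\mathcal N$ carries a probability measure with finite $s$-energy. Let $N:=\lceil L^\zeta\rceil$. Sampling independently from this measure shows that there are distinct deterministic directions $n_1,\dots,n_N\in\mathcal N$ with
$$\sum_{i\ne j}\theta_{ij}^{-s}\lesssim N^2,\qquad\theta_{ij}:=|n_i-n_j|.\tag{6.1}$$
Take $\Lambda$ so large that Proposition 3.4 and Lemma 3.5 apply to each $n_i$, and that $\theta_{ij}\Lambda\ge L^\zeta$ for $i\neq j$.

Let $M:=\lfloor\Lambda/L^\zeta\rfloor$. For $1\le k\le M$, translate the problem $\mathcal E_\Lambda(n_i,\lambda_L)$ by a lattice point nearest to $kL^\zeta n_i$. If its minimizer satisfies the translate of (3.2), let $\Sigma_{ik}\subset B_{2\Lambda}$ be the piece given by Lemma 3.5. Otherwise, let $\Sigma_{ik}$ be empty.

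Set $F:=\sum_{i,k}1_{\Sigma_{ik}}$. Each piece is nonempty with probability at least $1/2$, so
$$E\int F\gtrsim NM\Lambda^{d-1}.\tag{6.2}$$

**2. Two pieces have a small intersection.** Let $i\ne j$ and $\theta:=\theta_{ij}$. Slice $\Sigma_{ik}\cap\Sigma_{jk'}$ by two-dimensional planes parallel to the span of $n_i$ and $n_j$. If $x$ and $x'$ lie in one slice, then Lemma 3.5(2) gives
$$\theta|x-x'|\lesssim|n_i\cdot(x-x')|+|n_j\cdot(x-x')|\lesssim1+|x-x'|^\zeta.$$
So the slice has diameter $\lesssim\theta^{-1/(1-\zeta)}=\theta^{-1-s}$. It meets each line parallel to $n_i$ in length at most $2$, so its area is also $\lesssim\theta^{-1-s}$. Integrating over the slices,
$$|\Sigma_{ik}\cap\Sigma_{jk'}|\lesssim\theta^{-1-s}\Lambda^{d-2}.$$

**3. The second moment.** On $\Sigma_{ik}$ we have $|n_i\cdot x-kL^\zeta|\lesssim L^\zeta$. So $\Sigma_{ik}$ and $\Sigma_{jk'}$ can meet only if $|k-k'|\lesssim1+\theta_{ij}M$. For each $k$, this leaves $O(1)$ values of $k'$ when $i=j$, and $O(\theta_{ij}M)$ values when $i\neq j$.

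Using (6.1) and $NM\gtrsim\Lambda$, we obtain the deterministic bound
$$\int F^2\lesssim NM\Lambda^{d-1}+M^2\Lambda^{d-2}\sum_{i\ne j}\theta_{ij}^{-s}\lesssim N^2M^2\Lambda^{d-2}.$$
By (6.2) and the Cauchy–Schwarz inequality,
$$E\,|\{F>0\}|\ge\frac{\big(E\int F\big)^2}{E\int F^2}\gtrsim\Lambda^d .$$
If $\{F>0\}$ meets the cell at $x$, then $\mathcal A_L(x)$ occurs, by Lemma 3.5(3). Only $O(\Lambda^d)$ cells meet $B_{2\Lambda}$. Hence $P(\mathcal A_L(0))\ge c$, where $c>0$ does not depend on $L$.

**4. Passing to the limit.** With probability at least $c$, the event $\mathcal A_L(0)$ occurs for all large dyadic $L$. By Lemma 2.1(4), along a subsequence the corresponding sets converge to a minimal set $A$, and the directions converge to some $n\in\mathcal N$. The volume bounds in Lemma 2.1(1) pass to the limit, so $\partial A$ meets $\overline B_K$. Moreover,
$$I(A,n,B_\rho)\le K\rho^{2d-1+\zeta}\qquad\text{for all }\rho\ge1.$$

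The perimeter bound in Lemma 2.1(1) makes the sets $\rho^{-1}A$ precompact in $L^1_{\rm loc}$ as $\rho\to\infty$. Since $\zeta<1$, any limit $A_\infty$ has $I(A_\infty,n,B)=0$ for every ball $B$. Thus $A_\infty=\{n\cdot x<\xi\}$ for some $\xi\in[-\infty,\infty]$. By Lemma 2.1(1), both $A_\infty$ and its complement have positive volume in every ball about the origin. So $\xi=0$, and $n\in\Theta$.

The event $\{\Theta\cap\mathcal N\ne\varnothing\}$ is shift invariant and has positive probability. By ergodicity, it has probability one. ∎

### 6.2 Proof of Theorem 1.1 and Corollary 1.3

If the law of $\tau$ is rotation invariant, then $E\,\mathcal E_\Lambda(n)$ does not depend on $n$. So $\varphi(p)=\kappa|p|$ for some $\kappa\ge a$, and every direction is $\kappa$-curved. Closed spherical caps have dimension $d-1>s_d$. Applying Theorem 1.2 to countably many caps shows that $\Theta$ is dense.

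Next, fix $s\in(s_d,D)$. Choose a compact subset $\mathcal N$ of the sphere, of dimension $s$, whose $\epsilon$-neighborhoods have measure $O(\epsilon^{D-s})$. A bi-Lipschitz copy of a self-similar Cantor set will do.

A uniformly random rotation of $\mathcal N$ meets a given cap of radius $\epsilon$ with probability $O(\epsilon^{D-s})$. So it almost surely misses any given set of dimension less than $D-s$. On the other hand, Theorem 1.2 and Fubini's theorem show that almost surely $\Theta$ meets almost every rotation of $\mathcal N$. Hence $\dim\Theta\ge D-s$. Letting $s\downarrow s_d$ proves Theorem 1.1.

For the corollary, note that the set of $\kappa$-curved directions is closed for each $\kappa$. By Theorem 1.2 and Section 2.3, it is enough to show that the set of all curved directions has dimension greater than $s_d$.

By [18], this set carries the surface area measure of the Wulff shape, which settles the first case. In the second case, the boundary point with normal $n$ is $\nabla\varphi(n)$. So $\nabla\varphi$ is an $\alpha$-Hölder map from the curved directions onto a set of dimension $d-1$. The curved directions therefore have dimension at least $\alpha(d-1)>s_d$. ∎

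### 6.3 Proof of Lemma 3.5

For $y\in n^\perp$, define the net height
$$h(y):=\int_{\mathbb R}(1_A-1_H)(y+\xi n)\,d\xi.$$
For dyadic $r\ge1$, let $M_r(y)$ be the average of $|h(y+v)-h(y)|$ over $v\perp n$ with $|v|\le r$. Let $I_r(y)$ be the measure of the set of pairs $(x,x')$ such that
$$x\notin A,\quad x'\in A,\quad n\cdot x\le n\cdot x',\quad|x-x'|\le3r,\quad\operatorname{dist}(x,y+\mathbb Rn)\le r.$$
By (3.2),
$$\int|h|\lesssim L^\beta\Lambda^D,\qquad\int M_r\lesssim r^\beta\Lambda^D,\qquad\int I_r\lesssim r^{2d-1+\beta}\Lambda^D.$$

Let $G$ be the set of $y\in n^\perp\cap B_{\Lambda/2}$ such that

- (a) $|h(y)|\le K_0L^\zeta$;
- (b) $M_r(y)\le K_0r^\zeta$ and $I_r(y)\le K_0r^{2d-1+\zeta}$ for all dyadic $r\ge1$;
- (c) the line $y+\mathbb Rn$ meets $\partial A$ only where $|n\cdot x|<L$.

Since $\zeta>\beta$, Markov's inequality shows that (a) and (b) exclude a set of measure $\lesssim\Lambda^D/K_0$. If (c) fails, then by Lemma 2.1(2), the set $A\triangle H$ has volume at least $cL^d$ within distance $L$ of the line. So (c) excludes a set of measure $\lesssim|A\triangle H|/L\lesssim L^{\beta-1}\Lambda^D$. For large $K_0$ and $L$, the set $G$ fills at least half of the disc.

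Define
$$\Sigma:=\{y+\xi n:\ y\in G,\ |\xi-h(y)|\le1\}.$$
Property 1 is immediate.

Let $y,y'\in G$, and let $r\ge1$ be the least power of two with $|y-y'|\le r$. Averaging over the disc of radius $r$ about $y$ gives
$$|h(y)-h(y')|\le M_r(y)+2^DM_{2r}(y')\lesssim r^\zeta .$$
With (a), this proves property 2.

For property 3, fix $y\in G$. Let $x_-$ and $x_+$ be the lowest and highest points of $\partial A$ on the line $y+\mathbb Rn$. The line lies in $A$ below $x_-$ and outside $A$ above $x_+$. So $y+h(y)n$ lies between these two points.

Suppose that $r\le|x_+-x_-|<2r$ for some dyadic $r\ge1$. By (c), $r\le2L$, so $\lambda_Lr$ is small. Lemma 2.1(1) shows that $B_{r/4}(x_-)\setminus A$ and $B_{r/4}(x_+)\cap A$ each have volume at least $cr^d$. Every pair of points from these two sets is counted in $I_r(y)$. Thus
$$c^2r^{2d}\le I_r(y)\le K_0r^{2d-1+\zeta},$$
and $r$ is bounded by a constant. Hence $y+h(y)n$ lies within a bounded distance of $\partial A$.

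Finally, suppose that $x$ is within distance $2\sqrt d$ of the line over $y\in G$. Then $I(A,n,B_\rho(x))\le I_r(y)$ for the least dyadic $r\ge\rho+2\sqrt d$. Condition (b) completes the proof. ∎

## 7. Future work

1. The main open problem is to remove the hypothesis in Corollary 1.3. The remaining Wulff shapes have very few normals; polytopes are examples. Facets should correspond to localized interfaces, so we expect non-constant ground states in that case too.
2. In three dimensions, does each fixed direction almost surely lie outside $\Theta$? The count in Section 1.2 suggests that $\dim\Theta=d-1-\zeta/(1-\zeta)$, where $\zeta$ is the true roughness exponent. The numerical value $\zeta\approx0.41$ of [19] would give about $1.3$.
3. The bounds $a\le\tau\le b$ should be replaceable by moment conditions. This would bring in ferromagnets on Poisson–Voronoi tessellations.
4. Does the same mechanism produce interface Gibbs states at low positive temperature?

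## Appendix. Miscellaneous proofs

*Proof of Lemma 2.1.* The arguments are the usual ones for sets of finite perimeter [15].

(1) Let $V(s):=|A\cap B_s(x)|$, which is positive for $s>0$. Comparing $A$ with $A\setminus B_s(x)$ gives, for almost every $s<\rho$,
$$a\operatorname{Per}(A;B_s(x))\le bV'(s)+\lambda V(s).$$
This proves the upper bound on the perimeter. The isoperimetric inequality then gives $V^{D/d}\lesssim V'+\lambda V$. Since $\lambda V\lesssim\lambda sV^{D/d}$, the last term can be absorbed. Integrating gives $V(\rho)\ge c\rho^d$. The complement is treated in the same way, and the relative isoperimetric inequality gives the lower bound on the perimeter.

(2) Suppose that $n\cdot x\ge\rho$. For $s<\rho$, the set $A\setminus B_s(x)$ is a competitor in (2.1), and its penalty is no larger than that of $A$. So the argument in (1) applies with $\lambda=0$. If $n\cdot x\le-\rho$, use $A\cup B_s(x)$ instead.

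(3) There are $O((\Lambda/\rho)^D)$ cubes within distance $\rho$ of $\partial B_\Lambda$ or of $\partial H\cap B_{2\Lambda}$. Every other cube that meets $\partial A\cap B_{2\Lambda}$ contains a point $x\in\partial A$ to which (2) applies, and to which (1) applies if $\lambda\rho\le c$. In either case,
$$\operatorname{Per}(A;B_\rho(x))+\lambda|(A\triangle H)\cap B_\rho(x)|\gtrsim\rho^D.$$
These balls have bounded overlap, so (2.2) gives the result.

(4) The comparison in (1) bounds the perimeters of the $A_k$ on each fixed ball. So a subsequence converges in $L^1_{\rm loc}$ to a set $A$. Let $A\triangle A'\Subset B_R$. Choose $R'>R$ such that none of the sets has perimeter on $\partial B_{R'}$, and such that $1_{A_k}\to1_A$ in $L^1(\partial B_{R'})$ along a further subsequence. Replacing $A_k$ by $A'$ in $B_{R'}$ gives
$$\mu_{A_k}(B_{R'})\le\mu_{A'}(B_{R'})+b\int_{\partial B_{R'}}|1_{A_k}-1_A|+\lambda_k|B_{R'}|.$$
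By lower semicontinuity, $\mu_A(B_{R'})\le\mu_{A'}(B_{R'})$. ∎
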